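# Polylogarithmic Brownian approximation based on a sequential procedure for random walks on percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sequential procedure is proposed for coupling the random walk on a supercritical percolation cluster of $\mathbb Z^d$, $d\ge2$, with a Brownian motion. For almost every cluster, the distance between the two paths up to time $T$ is bounded by a power of $\ln T$. This improves the earlier bound $T^{1/3+o(1)}$. It is also shown that every coupling has error at least $c(\ln T)^{1+1/(2d-2)}$, so that the Komlós–Major–Tusnády rate $\ln T$ cannot be attained. The upper bound rests on a nonasymptotic inequality valid for every continuous local martingale.

**Keywords:** percolation cluster; quenched invariance principle; random conductances; sequential procedure; strong approximation.

## 1. Introduction

We study the Markov chain on $\mathbb Z^d$, $d\ge 2$, defined by
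$$
Z_0=0,\qquad P^\omega(Z_{k+1}=y\mid Z_k=x)=\frac{\omega_{xy}}{\pi(x)},\qquad \pi(x)=\sum_y\omega_{xy}. \tag{1.1}
$$
The conductances $\omega_{xy}=\omega_{yx}$ of the nearest-neighbour edges are independent, identically distributed, and may vanish. When they take the values $0$ and $1$, this is the simple random walk on a percolation cluster, a basic model of transport in a disordered medium.

Let $X$ be this walk, run in discrete or continuous time. For a frozen environment $\omega$, we want to construct $X$ and a standard Brownian motion $W$ on one probability space so that the error
$$
\mathcal R_T=\sup_{0\le t\le T}|X_t-\sigma W_t| \tag{1.2}
$$
is as small as possible. Here $\sigma^2$ is the effective diffusivity. The question of a quantitative coupling was raised in Biskup's survey [8].

For constant conductances the error is of order $\ln T$, by the theorem of Komlós, Major and Tusnády [19] and its multidimensional version [27]. Extensions to dependent increments, such as [7, 23], require the past to be forgotten quickly. They do not cover a walk in a frozen environment.

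The quenched invariance principle on the cluster was proved in [26] for $d\ge4$ and in [6, 22] for all $d\ge2$. General bounded conductances were treated in [9]. These proofs approximate the walk by a martingale and give no rate.

Rates were first obtained at a fixed time. The martingale method gave Berry–Esseen bounds of order at best $T^{-1/5}$ for positive conductances [1, 24]. On the cluster, quantitative homogenization was developed by Armstrong and Dario [3]. Dario [13] proved optimal bounds for the corrector. Dario and Gu [14] proved a local limit theorem with rate $T^{-1/2+\varepsilon}$.

For the whole path, the best result known to us is that of Gu, Su and Xu [18]. Using the local limit theorem and optimal transport, they constructed a coupling with mean error $T^{1/3+o(1)}$. The Skorokhod embedding, the usual tool for martingales, cannot give an error below $T^{1/4}$ (see the discussion in [15]).

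We show that the optimal error is polylogarithmic. We construct a coupling for which $\mathcal R_T=O((\ln T)^\kappa)$ almost surely, in every dimension $d\ge2$. If closed edges occur, we also show that every coupling eventually satisfies $\mathcal R_T\ge c(\ln T)^{1+1/(2d-2)}$. The best exponent of the logarithm is not determined.

The approach comes from the sequential drift estimator of Galtchouk and Pergamenshchikov [16], whose principle goes back to [10, 20, 25]. They stop a weighted sum of increments when the observed information reaches a threshold, and correct the last weight so that the threshold is met exactly. The leading stochastic term is then exactly Gaussian. A concentration inequality for the information shows that little is lost.

Applied once on $[0,T]$, this device adds or discards a variance of order $\sqrt T$, which again costs $T^{1/4}$. We apply it after every unit of information and spread each correction over the remaining time. A variance surplus $\xi$ spread over a time $y$ changes the weights by about $\xi/(2y)$. Its cost in squared error is of order $\xi^2/y$, and such costs have a logarithmic sum. The correction must work for all terminal times at once, so the correction coefficient becomes an operator.

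In place of the concentration inequality used in [16], we need square-root fluctuations of the bracket of the walk on every time scale. We derive them from the corrector bound of [13].

Section 2 describes the environments, and Section 3 the procedure. Nonasymptotic bounds are stated in Section 4 and asymptotic bounds in Section 5. The main proofs occupy Section 6. The Appendix contains the results quoted from the literature and the technical proofs.

## 2. Class of environments

Let $\mathbf P$ be the law of the conductances. We assume that, for some $0<\lambda\le 1$,
$$
\mathbf P(\omega_e\in\{0\}\cup[\lambda,1])=1,\qquad \mathbf P(\omega_e>0)>p_c(d), \tag{2.1}
$$
where $p_c(d)$ is the bond percolation threshold. An edge is open if its conductance is positive. We write $\mathcal C$ for the infinite open cluster, $\theta=\mathbf P(0\in\mathcal C)$, and $\mathbf P_0=\mathbf P(\cdot\mid 0\in\mathcal C)$.

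Set $X_t=Z_k$ for $\tau_k\le t<\tau_{k+1}$, where
$$
\tau_0=0,\qquad \tau_{k+1}-\tau_k=\eta_k\,\frac{\mu(Z_k)}{\pi(Z_k)} .
$$
Three cases are treated together. For the discrete time walk, $\eta_k=1$ and $\mu=\pi$. For the constant speed and variable speed walks, the $\eta_k$ are independent standard exponential variables, independent of $Z$, and $\mu=\pi$ or $\mu=1$ respectively. In all cases $1/(2d)\le\mu/\pi\le1/\lambda$ on $\mathcal C$.

Let $\chi$ be the corrector, so that $\Phi(x)=x+\chi(x)$ is harmonic on $\mathcal C$ (Theorem A.1). For $x\in\mathcal C$ put
$$
\Gamma(x)=\sum_y\omega_{xy}(\Phi(y)-\Phi(x))(\Phi(y)-\Phi(x))^\top .
$$
By lattice symmetry, $\mathbf E[\Gamma(0);\,0\in\mathcal C]$ is a multiple of the identity. It is nonzero because $\Phi$ is not constant. We define $\sigma>0$ by requiring that the stationary field
$$
V(x)=\bigl(\Gamma(x)-\sigma^2\mu(x)I\bigr)\mathbf 1_{\{x\in\mathcal C\}} \tag{2.2}
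$$
have mean zero.

The constants $c,C$ depend only on $d$ and the law of $\omega_e$. In statements about a general martingale they depend only on $d$. For a large integer $n$, the letter $L$ denotes a quantity $(\ln n)^C$, whose exponent may increase from line to line.

An event is called *very likely* if its complement has probability at most $n^C\exp(-\ln^2n)$. This property is preserved by intersections of polynomially many events with a common constant $C$. We put $q=\ln^2n$. By Markov's inequality, the event $\{|Y|\le \mathrm e\|Y\|_q\}$ is very likely.

A *flow* is an antisymmetric function $J$ on oriented edges. Its divergence is $\operatorname{div}J(x)=\sum_yJ(x,y)$.

**Proposition 2.1.** *There is a very likely set of environments $\mathcal G_n$ on which:*

1. *$|\chi(x)-\chi(y)|\le L$ for all $x,y\in\mathcal C\cap[-n,n]^d$;*
2. *each entry of $V$ coincides on $\mathcal C\cap[-n,n]^d$ with the divergence of a flow $J$ which vanishes on closed edges and satisfies $|J|\le L$.*

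The proof is in Appendix A.3.

## 3. Sequential procedure

Let $M$ be a continuous local martingale in $\mathbb R^d$ for a filtration $(\mathcal F_t)$ satisfying the usual conditions. Assume $M_0=0$, and let $\langle M\rangle$ be its matrix bracket. We introduce the stopping times
$$
t_k=\inf\{t\ge0:\ t+\operatorname{tr}\langle M\rangle_t\ge k\},\qquad k\ge0, \tag{3.1}
$$
which increase to infinity, and put
$$
s_k=t_k-t_{k-1},\qquad A_k=\langle M\rangle_{t_k}-\langle M\rangle_{t_{k-1}},\qquad \xi_k=A_k-s_kI .
$$
Then $s_k+\operatorname{tr}A_k=1$ and $\|\xi_k\|\le1$.

A function $f\in L^2(\mathbb R_+)$ is regarded as a plan of weights for the future increments of $M$. The weight used on the next step is
$$
w(f)=\int_0^1f(u)\,du .
$$
Let $\Pi$ be the projection which replaces $f$ on $[0,1]$ by $w(f)$. Let $S_bf=f(\cdot+b)$ be the left shift and $S_b^*$ its adjoint.

Write $\mathbf 1_y=\mathbf 1_{[0,y]}$. The functions $\psi_y(u)=(y/u)\mathbf 1_{\{u>y\}}$ have dense span and satisfy $\langle\psi_y,\psi_z\rangle=\min(y,z)$. Hence $U\mathbf 1_y=\psi_y$ defines a unitary operator. It is the classical Cesàro operator minus the identity [11].

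For $a,s\in[0,1]$ we define the correction operator
$$
G_{a,s}=U^{-1}S_sS_a^*\,U\,S_a\Pi . \tag{3.2}
$$
It updates the plan after a step of duration $s$ and variance $a$, and it is strongly continuous in $(a,s)$.

**Lemma 3.1.** *For every $f\in L^2(\mathbb R_+)$,*
$$
\|G_{a,s}f\|^2+a\,w(f)^2\le\|f\|^2 .
$$
*If $y\ge2$, equality holds for $f=\mathbf 1_{y+s}$, and*
$$
\|G_{a,s}\mathbf 1_{y+s}-\mathbf 1_y+(a-s)h_y\|\le Cy^{-3/2},
\qquad h_y=\int_0^\infty\frac{y}{(y+z)^3}\mathbf 1_{y+z}\,dz .
$$
*Moreover, $\|h_y\|\le y^{-1/2}$.*

The proof is in Appendix A.4.

On $\mathbf H=L^2(\mathbb R_+;\mathbb R^d)$, let $G_k$ act as $G_{a,s_k}$ on the component in the eigenspace of $A_k$ with eigenvalue $a$. This operator is $\mathcal F_{t_k}$-measurable. By Lemma 3.1, the quadratic form
$$
\mathsf D_k(f)=\|f\|^2-\|G_kf\|^2-|A_k^{1/2}w(f)|^2 \tag{3.3}
$$
is nonnegative. It vanishes at $\mathbf 1_zv$ for $z\ge3$ and $v\in\mathbb R^d$, and therefore on the closed span of these functions. For $y\ge2$ we also have
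$$
\begin{aligned}
\|G_k(\mathbf 1_{y+s_k}v)-\mathbf 1_yv+h_y\xi_kv\|&\le Cy^{-3/2}|v|,\\
\|G_k(\mathbf 1_{y+s_k}v)-\mathbf 1_yv\|&\le Cy^{-1/2}|v|.
\end{aligned} \tag{3.4}
$$

For $f\in\mathbf H$, set $f_0=f$ and $f_k=G_kf_{k-1}$, and define
$$
\mathcal N(f)=\sum_{k\ge1}w(f_{k-1})\cdot(M_{t_k}-M_{t_{k-1}}).
$$
The weights are predictable. By (3.3), the total bracket of this stochastic integral satisfies
$$
\langle f,Qf\rangle:=\sum_{k\ge1}|A_k^{1/2}w(f_{k-1})|^2\le\|f\|^2 .
$$
This defines a random operator $0\le Q\le I$. We take an isonormal Gaussian process $\zeta$ on $\mathbf H$, independent of $\mathcal F_\infty$, and complete the variance to the threshold $\|f\|^2$:
$$
\mathcal W(f)=\mathcal N(f)+\zeta\bigl((I-Q)^{1/2}f\bigr).
$$
Conditioning on $\mathcal F_\infty$ gives
$$
E\,\mathrm e^{i\mathcal W(f)}
=\mathrm e^{-\|f\|^2/2}\,E\exp\bigl(i\mathcal N(f)+\tfrac12\langle f,Qf\rangle\bigr)
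=\mathrm e^{-\|f\|^2/2},
$$
since the exponential martingale involved is bounded. As $\mathcal W$ is linear, it is isonormal. Consequently
$$
v\cdot W_t=\mathcal W(\mathbf 1_tv),\qquad v\in\mathbb R^d, \tag{3.5}
$$
defines a standard Brownian motion, of which we take a continuous version.

**Remark 3.1.** The operators $G_k$ play the part of the correction coefficient in [10, 16]. Completing a stopped martingale by independent Gaussian noise is a known device; a matrix version appears in [12].

## 4. Nonasymptotic approximation

Put $\Xi_t=\langle M\rangle_t-tI$ and
$$
\Omega_t(y)=\sup_{(t-y)_+\le u\le u'\le t}\|\Xi_{u'}-\Xi_u\|,
\qquad
\rho_t=1+\int_1^\infty\frac{\min(\Omega_t(y),y)}{y^{3/2}}\,dy. \tag{4.1}
$$
Fix $t$ and a unit vector $v$, and take $f=\mathbf 1_tv$. The error of the procedure is
$$
v\cdot(W_t-M_t)=\int_0^\infty\phi_u\cdot dM_u+\zeta\bigl((I-Q)^{1/2}f\bigr),
$$
where $\phi_u=w(f_{k-1})-v\mathbf 1_{\{u\le t\}}$ for $t_{k-1}<u\le t_k$. Its accumulated variance is
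$$
\Sigma=\int_0^\infty\phi_u^\top d\langle M\rangle_u\,\phi_u+\|f\|^2-\langle f,Qf\rangle .
$$

**Proposition 4.1.** *Almost surely, $\Sigma\le C\rho_t^2$.*

The proof is in Appendix A.5.

Condition on $\mathcal F_\infty$ and use the exponential supermartingale. For every real $\alpha$, this gives
$$
E\exp\bigl(\alpha\, v\cdot(W_t-M_t)-\alpha^2\Sigma/2\bigr)\le1 .
$$
Markov's inequality, applied to each coordinate, now yields the following result.

**Theorem 4.2.** *For every continuous local martingale $M$ in $\mathbb R^d$ with $M_0=0$, the Brownian motion (3.5) satisfies, for all $t,r,z>0$,*
$$
P\bigl(|M_t-W_t|>zr,\ \rho_t\le r\bigr)\le 2d\exp(-cz^2). \tag{4.2}
$$

We apply this theorem to the walk. Fix $\omega$ with $0\in\mathcal C$. Let $\widetilde W$ be a real Brownian motion independent of $(\eta_k)$. Let $(\widetilde{\mathcal F}_u)$ be its completed filtration, with all the $\eta_k$ included at time zero. Generate $Z_{k+1}$ as a function of $Z_k$ and $\widetilde W_{k+1}-\widetilde W_k$. Since $\Phi$ is harmonic,
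$$
\widetilde M_u=\sigma^{-1}E^\omega\bigl[\Phi(Z_{k+1})-\Phi(0)\mid\widetilde{\mathcal F}_u\bigr],\qquad k\le u\le k+1,
$$
is a continuous martingale.

The linear interpolation of $(\tau_k)$ is adapted, continuous and strictly increasing to infinity. If $u(t)$ is its inverse, then $M_t=\widetilde M_{u(t)}$ is a continuous local martingale with
$$
\sigma M_{\tau_k}=\Phi(Z_k)-\Phi(0). \tag{4.3}
$$
We call $(X,W)$, with $W$ given by (3.5), the *sequential coupling*. It does not depend on $T$.

**Proposition 4.3.** *Let $n=\lceil T^2\rceil$. Uniformly over $\omega\in\mathcal G_n$ with $0\in\mathcal C$, it is very likely under $P^\omega$ that, for all $0\le s\le t\le T$,*
$$
\|\Xi_t-\Xi_s\|\le L(1+\sqrt{t-s}),\qquad
|X_t-\sigma M_t|\le L,\qquad
|X_t-X_{\lfloor t\rfloor}|\le L .
$$

The proof is in Appendix A.6. It leads to the following bound.

**Theorem 4.4.** *Assume (2.1). There are constants $\kappa$ and $T_1$ such that, for every $T\ge T_1$, the sequential coupling satisfies*
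$$
P^\omega\bigl(\mathcal R_T>(\ln T)^\kappa\bigr)\le\exp(-\ln^2T) \tag{4.4}
$$
*on a set of environments of $\mathbf P_0$-probability at least $1-\exp(-\ln^2T)$.*

**Remark 4.1.** One always has $\rho_t\le1+4\sqrt{\Omega_t(t)}$, which is the size of the error given by a time change in dimension one. The gain comes from using all time scales. If $\Omega_t(y)$ is of order $\sqrt y$ for $y\le t$, then $\sqrt{\Omega_t(t)}$ is of order $t^{1/4}$, whereas $\rho_t$ is of order $\ln t$.

## 5. Asymptotic rates

We begin with the lower bound.

**Theorem 5.1.** *Assume (2.1) and $\mathbf P(\omega_e=0)>0$. There is $c>0$ such that, for $\mathbf P_0$-almost every $\omega$, every coupling of $X$ with a standard Brownian motion satisfies*
$$
\liminf_{T\to\infty}\frac{\mathcal R_T}{(\ln T)^{1+1/(2d-2)}}\ge c\qquad\text{a.s.} \tag{5.1}
$$

**Theorem 5.2.** *Assume (2.1). There is $\kappa<\infty$ such that, for $\mathbf P_0$-almost every $\omega$, the sequential coupling satisfies*
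$$
\mathcal R_T=O\bigl((\ln T)^\kappa\bigr) \tag{5.2}
$$
*almost surely and in $L^p(P^\omega)$ for every $p<\infty$.*

The coupling also gives rates in the quenched limit theorems.

**Theorem 5.3.** *Assume (2.1). For $\mathbf P_0$-almost every $\omega$, the Prokhorov distance between the law of $(X_{Tu}/(\sigma\sqrt T))_{0\le u\le1}$ and Wiener measure is $O(T^{-1/2}(\ln T)^\kappa)$. Moreover,*
$$
\sup_{A\ \mathrm{convex}}\bigl|P^\omega(X_T\in A)-P(\sigma W_T\in A)\bigr|=O\bigl(T^{-1/2}(\ln T)^\kappa\bigr). \tag{5.3}
$$

**Remark 5.1.** In the plane, (5.1) gives the order $(\ln T)^{3/2}$. In every dimension $d\ge2$, an arbitrarily small density of closed edges destroys the rate $\ln T$ of the full lattice.

**Remark 5.2.** The power $T^{-1/2}$ in (5.3) is optimal. The slab $\{0<x_1<1\}$ contains no lattice point and has Gaussian probability of this order.

## 6. Proofs

### 6.1. Lower bound

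We prove Theorem 5.1. The walk occasionally enters a large room through a thin corridor. It then stays confined for longer than a Brownian motion can imitate.

**The trap.** Let $m$ be a large integer, and put
$$
\ell=m^{d-1},\qquad N=2\ell^2m^d .
$$
For a vertex $x$, let $x^{(i)}=x+ie_1$ for $0\le i\le\ell$, and let $B=x^{(\ell)}+\{0,\dots,m-1\}^d$. Write $\partial B$ for the set of vertices of $B$ with a neighbour outside $B$. There is a *trap at $x$* if:

- the edges $x^{(i)}x^{(i+1)}$, and all edges joining two vertices of $\partial B$, are open;
- all other edges at $x^{(1)},\dots,x^{(\ell-1)}$, and all other edges leaving $B$, are closed;
- at least $\theta m^d/2$ vertices of $B$ are joined to $\partial B$ by open paths in $B$.

The first two conditions concern at most $C\ell$ edges. The third depends only on edges with an endpoint in $B\setminus\partial B$, so it is independent of them. It has probability at least $\theta/2$, because each vertex is joined to $\partial B$ with probability at least $\theta$. Thus a trap has probability at least $\mathrm e^{-C\ell}$.

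Given a trap, let $D$ consist of $x^{(1)},\dots,x^{(\ell-1)}$ and the open component of $\partial B$ in $B$. The walk can leave $D$ only through $x$. Let $P_D$ be the transition operator killed outside $D$. It is self-adjoint in $\ell^2(\pi)$.

Define $\varphi(x^{(i)})=i/\ell$, with $\varphi=1$ on $D\cap B$ and $\varphi=0$ outside $D$. Its Dirichlet energy is at most $1/\ell$. Also $\|\varphi\|_\pi^2\ge cm^d$ and $\pi(D)\le Cm^d$. Since $N$ is even, Jensen's inequality for the spectral measure gives
$$
\langle\varphi,P_D^N\varphi\rangle_\pi\ge\|\varphi\|_\pi^2\Bigl(1-\frac{C}{\ell m^d}\Bigr)^N\ge\pi(D)\,\mathrm e^{-C\ell}.
$$
Hence there is $z\in D$ from which the walk stays in $D$ for $N$ steps with probability at least $\mathrm e^{-C\ell}$.

The effective resistance between $x$ and $z$ is at most $|D|/\lambda$. So the walk started at $x$ reaches $z$ before returning to $x$ with probability at least $\lambda/(2d|D|)$. The product of these two bounds and the probability of a trap is at least $\mathrm e^{-C_1\ell}$.

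**The walk finds a trap.** Given a large $n$, choose the largest $m$ for which $C_1\ell\le\frac18\ln n$. Let $\varsigma_j$ be the first time at which the first coordinate of $Z$ equals $3j\ell$. We work under the joint law of the walk and the unconditioned environment. If the origin is isolated, the walk stays there.

Let $\mathcal H_j$ be generated by the walk up to $\varsigma_j$ and by the conductances of edges with an endpoint in $\{x_1<3j\ell\}$. The probability of a path stopped at $\varsigma_j$ involves only these conductances. Thus, given $\mathcal H_j$ and on $\{\varsigma_j<\infty\}$, the other conductances have their original law. They determine whether there is a trap at $Z_{\varsigma_j}$, and such a trap does not reach the next level.

Call trial $j$ successful if, between $\varsigma_j$ and $\varsigma_{j+1}$, the walk spends $N$ consecutive steps in a set of diameter at most $2d\ell$. On $\{\varsigma_j<\infty\}$, success has conditional probability at least $n^{-1/8}$. On $\{\varsigma_{j+1}<\infty\}$, it is determined by $\mathcal H_{j+1}$. With $j_n=\lfloor n^{1/4}\rfloor$, we get
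$$
P\bigl(\varsigma_{j_n+1}<\infty,\ \text{trials }1,\dots,j_n\text{ all fail}\bigr)\le(1-n^{-1/8})^{j_n}.
$$
This is summable in $n$.

The maximum of a real Brownian motion on $[0,2^j]$ is below $C2^{j/3}$ with probability $O(2^{-j/6})$. Apply Theorem 5.2 in discrete time; its proof below does not use this subsection. On $\{0\in\mathcal C\}$ we find that $\max_{k\le n}Z_k\cdot e_1\ge n^{1/3}$ for all large $n$, and hence $\varsigma_{j_n+1}\le n$. By the Borel–Cantelli lemma and Fubini's theorem, for $\mathbf P_0$-almost every $\omega$, almost surely, a successful trial occurs before step $n$ for all large $n$.

We have $N/\ln n\to\infty$. Cramér's bound therefore shows that, eventually, $\tau_n\le2n/\lambda$ and any $N$ consecutive steps before step $n$ last at least $N/(4d)$. So $X$ has oscillation at most $2d\ell$ on some interval of length $N/(4d)$ contained in $[0,2n/\lambda]$.

**Brownian motion is not confined.** Put $r^2=\epsilon N/\ln n$. Any interval of length $N/(4d)$ contains at least $c\epsilon^{-1}\ln n$ consecutive intervals of length $r^2$, the first of which starts at an integer. On each of them, independently, the increment of $W$ exceeds $r$ in norm with a fixed positive probability.

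For small $\epsilon$, the probability that $W$ has oscillation at most $r$ on some interval of length $N/(4d)$ in $[0,2n/\lambda]$ is therefore $O(n^{-2})$. Almost surely this happens for only finitely many $n$.

The two almost sure statements concern the laws of $X$ and $W$ separately, so they hold under every coupling. For large $T$ and $n=\lfloor\lambda T/2\rfloor$, they give
$$
2\mathcal R_T\ge\sigma r-2d\ell .
$$
Finally, $\ell\asymp\ln n$ and $r\asymp(\ell m^d)^{1/2}\asymp(\ln n)^{1+1/(2d-2)}$. This proves (5.1). ∎

### 6.2. Upper bound

We first prove Theorem 4.4. Let $n=\lceil T^2\rceil$, and take $\omega\in\mathcal G_n$ with $0\in\mathcal C$. On the event of Proposition 4.3,
$$
\Omega_t(y)\le 2L\sqrt{\min(y,T)},\qquad t\le T,\ y\ge1 .
$$
Thus $\rho_t\le CL\ln T$ for all $t\le T$.

Apply (4.2) with $z=C\ln n$ at every integer $t\le T$. It follows that $|M_t-W_t|\le L$ at all these times is very likely. It is also very likely that $W$ has oscillation at most $C\ln n$ on each interval $[j,j+1]$, $j\le T$. Together with the last two bounds of Proposition 4.3, this shows that $\mathcal R_T\le L$ is very likely.

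For large $T$ we have $\theta^{-1}n^C\exp(-\ln^2n)\le\exp(-\ln^2T)$. Proposition 2.1 now completes the proof of Theorem 4.4.

Apply the Borel–Cantelli lemma along $T=2^j$ and use the monotonicity of $\mathcal R_T$. After increasing $\kappa$, we find that, for $\mathbf P_0$-almost every $\omega$, (4.4) holds for all $T\ge T_0(\omega)$. A second application gives the almost sure part of Theorem 5.2.

The number of jumps up to time $T$ is at most $T$, or is dominated by a Poisson variable of mean $2dT$. Hence $E^\omega\mathcal R_T^{2p}\le C_pT^{2p}$. The Cauchy–Schwarz inequality and (4.4) give the $L^p$ bound.

The Prokhorov bound in Theorem 5.3 follows from (4.4) by scaling. The standard Gaussian measure of the $\epsilon$-neighbourhood of the boundary of a convex set is at most $C\epsilon$ (see [5]). This and (4.4) give (5.3). ∎

## 7. Conclusion

On a supercritical percolation cluster, the optimal error of Brownian approximation lies between two powers of $\ln T$, and the lower power is strictly greater than one. The upper exponent obtained here depends on the stretched exponential exponent in Theorem A.1 and is not explicit. Whether $1+1/(2d-2)$ is the true exponent remains open.

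The martingale bound (4.2) uses no stationarity, mixing or reversibility. To apply it in another medium, one needs a martingale approximation and a bound on the oscillation of its bracket.

## Appendix

### A.1. The corrector and the geometry of the cluster

We use two known results. In the first, existence and uniqueness can be found in [3] (see also [6, 9]). The tail bound is a form of the main theorem of [13].

**Theorem A.1.** *Assume (2.1). Almost surely there is a map $\chi:\mathcal C\to\mathbb R^d$, unique up to an additive constant, such that $\chi(x)=o(|x|)$ and $\Phi(x)=x+\chi(x)$ satisfies*
$$
\sum_y\omega_{xy}(\Phi(y)-\Phi(x))=0,\qquad x\in\mathcal C .
$$
*There are $s,C>0$ such that, for all $x,y\in\mathbb Z^d$ and $u>0$,*
$$
\mathbf P\bigl(x,y\in\mathcal C,\ |\chi(x)-\chi(y)|>Cu\ln^{1/2}(2+|x-y|)\bigr)\le2\exp(-u^s).
$$

By uniqueness, the increments of $\chi$ are covariant under translations and lattice symmetries.

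**Theorem A.2** ([17, Chapter 8] and [2, Theorem 1.1]). *Let $\mathcal C(0)$ be the cluster of the origin in supercritical bond percolation, and let $d_\omega$ be the graph distance along open edges. Then*
$$
\mathbf P(k\le|\mathcal C(0)|<\infty)\le C\exp(-ck^{(d-1)/d}),\qquad
\mathbf P(C|y|<d_\omega(0,y)<\infty)\le C\mathrm e^{-c|y|}.
$$

Let $x^*$ be a point of $\mathcal C$ nearest to $x$ in the maximum norm, and put $K=\lceil\ln^9n\rceil$.

**Lemma A.3.** *It is very likely that $|x^*-x|_\infty\le K$ and $d_\omega(x^*,y^*)\le CK$ for all neighbours $x,y\in[-5n,5n]^d$.*

*Proof.* A cube of radius $K$ contains at least $cK^{d/2}$ disjoint cubes of radius $\lceil\sqrt K\rceil$. Independently, each has its centre joined to its boundary with probability at least $\theta$. By Theorem A.2, the probability that one of these centres lies in a finite cluster with at least $\sqrt K$ vertices is at most $CK^d\exp(-cK^{1/4})$. So it is very likely that $|x^*-x|_\infty\le K$ throughout $[-6n,6n]^d$.

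For neighbours $x,y$, the point $(x+5Ke_1)^*$ is then at distance between $2K$ and $8K$ from both $x^*$ and $y^*$. Apply the second bound of Theorem A.2 to all pairs at such distances in $[-7n,7n]^d$. ∎

### A.2. Concentration inequality

Fix a power of two $R\in[2n,4n)$ and put $\Lambda=[-R,R)^d\cap\mathbb Z^d$. The cubes obtained from $\Lambda$ by repeated halving, including $\Lambda$ itself, are called dyadic. In this subsection and the next, $V$ denotes a fixed entry $(i,j)$ of (2.2), and $V(B)=\sum_{x\in B}V(x)$.

**Lemma A.4.** *It is very likely that $|V(B)|\le Lr^{d-1}$ for every dyadic cube $B$, where $r$ is the side of $B$.*

*Proof.* We combine approximate locality with additivity, in the spirit of [4].

Define $Y_B$ as the sum of three terms: one; the oscillation of $\chi$ over the points of $\mathcal C$ in or adjacent to $B$; and the largest size of a finite cluster meeting $B$. A maximum of $n^C$ variables has $L^{3q}$-norm at most a constant times the largest of their norms. Theorems A.1 and A.2 therefore give $\|Y_B\|_{3q}\le L$.

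Let $\omega'$ agree with $\omega$ on the edges with both endpoints in $B$, and be resampled independently elsewhere. Primes refer to $\omega'$. Put $Y=Y_B+Y_B'$. We claim that
$$
|V(B)-V'(B)|\le CY^3r^{d-1}. \tag{A.1}
$$

On $B$ we have $|V|+|V'|\le CY^2$. A point of $B\cap(\mathcal C\setminus\mathcal C')$ is joined to $\partial B$ by an open path inside $B$. It thus belongs to a finite $\omega'$-cluster meeting $\partial B$. There are at most $Y|\partial B|$ such points. The same holds with the two environments exchanged. It remains to compare the sums over $D=B\cap\mathcal C\cap\mathcal C'$.

An open edge inside $B$ with one endpoint in $D$ has both endpoints in $D$. Put
$$
\mathcal E(\varphi,\psi)=\sum_{x,y\in D}\omega_{xy}(\varphi(y)-\varphi(x))(\psi(y)-\psi(x)).
$$
Since $\mu=\mu'$ on $B\setminus\partial B$, the difference of the two sums over $D$ equals
$$
\mathcal E(\Phi_i-\Phi_i',\Phi_j)+\mathcal E(\Phi_j-\Phi_j',\Phi_i')+O(Y^2r^{d-1}).
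$$
Summation by parts gives
$$
\mathcal E(\varphi,\psi)=-2\sum_{x\in D}\varphi(x)\sum_{y\in D}\omega_{xy}(\psi(y)-\psi(x)).
$$
For $\psi=\Phi_j$ or $\Phi_i'$, the inner sum vanishes off $\partial B$ and is $O(Y)$ on $\partial B$. After subtracting a constant, $\Phi-\Phi'=\chi-\chi'$ is bounded by $Y$ on $D$. This proves (A.1).

Let $\overline V(B)$ be the conditional expectation of $V(B)$ given the conductances inside $B$. Then $\overline V(B)=\mathbf E[V'(B)\mid\omega]$, so (A.1) yields
$$
\|V(B)-\overline V(B)\|_q\le Lr^{d-1}. \tag{A.2}
$$
For $r\ge2$, put $\delta(B)=\overline V(B)-\sum_{B'}\overline V(B')$, where $B'$ runs over the $2^d$ children of $B$. This variable is centred and depends only on the conductances inside $B$. Additivity of $V$ and (A.2) give $\|\delta(B)\|_q\le Lr^{d-1}$.

For a cube of side one, $\overline V=0$. Hence $\overline V(B)$ is the sum of $\delta(B')$ over all dyadic $B'\subseteq B$ of side at least two. The terms with a given side $r'$ are independent. By the Marcinkiewicz–Zygmund inequality, their sum has $L^q$-norm at most
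$$
C\sqrt q\,(r/r')^{d/2}L\,(r')^{d-1}\le C\sqrt q\,Lr^{d-1}.
$$
Here we used $d\ge2$. There are $O(\ln n)$ values of $r'$, so $\|V(B)\|_q\le Lr^{d-1}$. Markov's inequality and a union bound finish the proof. ∎

### A.3. Proof of Proposition 2.1

The first assertion follows from Theorem A.1 and a union bound. For the second, we work on the events of Lemmas A.3 and A.4.

Suppose that $g$ has zero sum on a cube of side $r$. Then $g$ is the divergence of a flow inside the cube bounded by $2r\|g\|_\infty$. To see this, let $g_i$ be the average of $g$ over the first $i$ coordinates, so that $g_0=g$ and $g_d=0$. The function $g_{i-1}-g_i$ has zero sum on every line parallel to $e_i$. Its partial sums define the flow on these lines.

Let $V_r$ be the function obtained by averaging $V$ over each dyadic cube of side $r$. Then $|V_r|\le L/r$, and on $\Lambda$,
$$
V=V_{2R}+\sum_{r=1,2,4,\dots,R}(V_r-V_{2r}).
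$$
Apply the preceding observation to $V_r-V_{2r}$ in every dyadic cube of side $2r$. The constant $V_{2R}$ is the divergence on $\Lambda$ of the flow equal to $x_1V_{2R}$ on each edge $(x,x+e_1)$ meeting $\Lambda$. Adding these flows, we obtain a flow $J_0$, carried by the edges meeting $\Lambda$, with $|J_0|\le L$ and $\operatorname{div}J_0=V$ on $\Lambda$.

We now move this flow onto the cluster. For each edge $\{x,y\}$ meeting $\Lambda$, send the amount $J_0(x,y)$ from $x^*$ to $y^*$ along a shortest open path. By Lemma A.3, any edge is used by at most $CK^d$ of these paths. The resulting flow satisfies $|J|\le L$ and
$$
\operatorname{div}J(z)=\sum_{x:\,x^*=z}\operatorname{div}J_0(x).
$$
If $z\in\mathcal C\cap[-n,n]^d$, every $x$ contributing to this sum is within distance $K$ of $z$, and so lies in $\Lambda$. Its contribution is $V(x)$, which vanishes off $\mathcal C$. Since $x^*=x$ on $\mathcal C$, we get $\operatorname{div}J(z)=V(z)$. ∎

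### A.4. Proof of Lemma 3.1

We have $\|S_a\Pi f\|^2=\|\Pi f\|^2-a\,w(f)^2$, and all the factors in (3.2) are contractions. This gives the first inequality.

Put $\xi=a-s$. For $y\ge2$ we have $S_a\Pi\mathbf 1_{y+s}=\mathbf 1_{y-\xi}$, and so
$$
(UG_{a,s}\mathbf 1_{y+s})(u)=\frac{y-\xi}{u-\xi}\,\mathbf 1_{\{u>y\}} .
$$
The squared norm of this function is $y-\xi=y+s-a$. This is the asserted equality.

For $u>y$,
$$
\frac1u\Bigl(y-\int_y^u\frac{\xi(y-\xi)}{(z-\xi)^2}\,dz\Bigr)=\frac{y-\xi}{u-\xi}.
$$
Applying $U^{-1}$, we obtain
$$
G_{a,s}\mathbf 1_{y+s}=\mathbf 1_y-\xi\int_y^\infty\frac{y-\xi}{z(z-\xi)^2}\mathbf 1_z\,dz .
$$
For $z\ge y\ge2$ and $|\xi|\le1$,
$$
\Bigl|\frac{y-\xi}{z(z-\xi)^2}-\frac y{z^3}\Bigr|\le\frac{C}{z^3}.
$$
Since $\|\mathbf 1_z\|=\sqrt z$ and $h_y=\int_y^\infty yz^{-3}\mathbf 1_z\,dz$, both remaining bounds follow by integration. ∎

### A.5. Proof of Proposition 4.1

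The argument is pathwise. Write $\Omega=\Omega_t$ and $\rho=\rho_t$. The function $\Omega$ is continuous, nondecreasing and bounded. Set
$$
b=\inf\{y\ge4:\ \Omega(u)\le u\text{ for all }u\ge y\}.
$$
If $b>4$, then $\Omega(b)\ge b$, and so $\rho\ge2\sqrt b$. In every case,
$$
\sqrt b+\int_b^\infty(1+\Omega(u))u^{-3/2}\,du\le C\rho. \tag{A.3}
$$
Put $y_k=t-t_k$. Let $m$ be the last index with $y_m\ge b$, or $m=0$ if there is none. Then $0\le y_m\le b+1$. If $m=0$, only the final step below is needed.

**The first-order correction.** For $0\le k\le m$, define
$$
\nu_k(z)=\sum_{l=1}^k\frac{y_l}{(y_l+z)^3}\,\xi_lv,\qquad
c_k=\int_0^\infty\mathbf 1_{y_k+z}\,\nu_k(z)\,dz .
$$
The derivative of $u\mapsto u(u+z)^{-3}$ is bounded in absolute value by $2(u+z)^{-3}$. For $u\ge y_k$, the indices $1\le l\le k$ with $y_l\le u$ form an interval $\{j,\dots,k\}$, and
$$
\Bigl\|\sum_{l=j}^k\xi_l\Bigr\|\le\|\xi_j\|+\|\Xi_{t_k}-\Xi_{t_j}\|\le1+\Omega(u).
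$$
Summation by parts therefore gives
$$
|\nu_k(z)|\le2\int_{y_k}^\infty\frac{1+\Omega(u)}{(u+z)^3}\,du .
$$
Put $g(y)=\int_y^\infty(1+\Omega(u))u^{-2}\,du$. Integrating in $z$ and using (A.3), we obtain
$$
\int_0^\infty|\nu_k(z)|\,dz\le g(y_k),\qquad
\|c_k\|\le\int_0^\infty\sqrt{y_k+z}\,|\nu_k(z)|\,dz\le C\rho. \tag{A.4}
$$

For $y\ge b$, definition (3.1) shows that the number of indices with $y\le y_k<2y$ is at most $1+(d+1)y+d\,\Omega(2y)\le Cy$. By (A.3),
$$
\sum_{j\ge0}(2^jb)^{1/2}g(2^jb)\le C\int_b^\infty(1+\Omega(u))u^{-3/2}\,du\le C\rho .
$$
Since $g$ is decreasing, it follows that
$$
\sum_{k=1}^my_k^{-1/2}g(y_k)\le C\rho,\qquad \sum_{k=1}^mg(y_k)^2\le C\rho^2. \tag{A.5}
$$

**The remainder.** Write
$$
f_k=\mathbf 1_{y_k}v-c_k+\varepsilon_k .
$$
Then $\varepsilon_0=0$. Since $c_k=h_{y_k}\xi_kv+\int_0^\infty\mathbf 1_{y_k+z}\nu_{k-1}(z)\,dz$, we have $\varepsilon_k=G_k\varepsilon_{k-1}+r_k$, where
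$$
\begin{aligned}
r_k={}&G_k(\mathbf 1_{y_{k-1}}v)-\mathbf 1_{y_k}v+h_{y_k}\xi_kv\\
&-\int_0^\infty\Bigl[G_k\bigl(\mathbf 1_{y_{k-1}+z}\nu_{k-1}(z)\bigr)-\mathbf 1_{y_k+z}\nu_{k-1}(z)\Bigr]dz .
\end{aligned}
$$
By (3.4), (A.4) and $g(y)\ge1/y$, we get $\|r_k\|\le Cy_k^{-1/2}g(y_k)$. The operators $G_k$ are contractions, so (A.5) gives
$$
\max_{k\le m}\|\varepsilon_k\|\le\sum_{k=1}^m\|r_k\|\le C\rho .
$$
By (3.3) and telescoping,
$$
\begin{aligned}
\sum_{k=1}^m\Bigl(|A_k^{1/2}w(\varepsilon_{k-1})|^2+\mathsf D_k(\varepsilon_{k-1})\Bigr)
&=\sum_{k=1}^m\bigl(\|\varepsilon_{k-1}\|^2-\|\varepsilon_k-r_k\|^2\bigr)\\
&\le2\sum_{k=1}^m\|\varepsilon_k\|\,\|r_k\|\le C\rho^2 .
\end{aligned}
$$
For $k\le m$, the function $\mathbf 1_{y_{k-1}}v-c_{k-1}$ lies in the null space of $\mathsf D_k$. Hence $\mathsf D_k(f_{k-1})=\mathsf D_k(\varepsilon_{k-1})$. Also
$$
w(f_{k-1})-v=w(\varepsilon_{k-1})-\int_0^\infty\nu_{k-1}(z)\,dz .
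$$
Using $\|A_k\|\le1$, (A.4) and (A.5), we arrive at
$$
\Sigma_0:=\sum_{k=1}^m\Bigl(|A_k^{1/2}(w(f_{k-1})-v)|^2+\mathsf D_k(f_{k-1})\Bigr)\le C\rho^2 .
$$

**The steps after $m$.** Put $\Sigma_1=\sum_{k>m}|A_k^{1/2}w(f_{k-1})|^2$. By (3.3), $\Sigma_1\le\|f_m\|^2$ and
$$
\|f\|^2-\langle f,Qf\rangle=\sum_{k=1}^m\mathsf D_k(f_{k-1})+\|f_m\|^2-\Sigma_1 .
$$
Moreover,
$$
\int_{t_m}^\infty\phi_u^\top d\langle M\rangle_u\,\phi_u
\le2\Sigma_1+2\bigl(y_m+\Omega(y_m)\bigr)\le2\Sigma_1+4(b+1).
$$
Thus $\Sigma\le\Sigma_0+2\|f_m\|^2+4(b+1)$. Finally,
$$
\|f_m\|\le\sqrt{b+1}+\|c_m\|+\|\varepsilon_m\|\le C\rho,
$$
where $\Sigma_0$, $c_m$ and $\varepsilon_m$ vanish if $m=0$. Together with (A.3), this proves the proposition. ∎

### A.6. Proof of Proposition 4.3

During its first $n$ steps the walk stays in $[-n,n]^d$. Put $\Delta_k=\langle\widetilde M\rangle_{k+1}-\langle\widetilde M\rangle_k$. Its conditional mean given $\widetilde{\mathcal F}_k$ is $\Gamma(Z_k)/(\sigma^2\pi(Z_k))$. Therefore
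$$
\Xi_{\tau_{k+1}}-\Xi_{\tau_k}
=\bigl(\Delta_k-E^\omega[\Delta_k\mid\widetilde{\mathcal F}_k]\bigr)
+(1-\eta_k)\frac{\mu(Z_k)}{\pi(Z_k)}I
+\frac{V(Z_k)}{\sigma^2\pi(Z_k)}. \tag{A.6}
$$
We show that, very likely, the sum of each of these three terms over $j\le k<m$ is at most $L\sqrt{m-j}$ in norm, for all $0\le j<m\le n$.

For $k<n$, Proposition 2.1 gives $|\widetilde M_u-\widetilde M_k|\le L$ on $[k,k+1]$. The conditional mean of the remaining bracket on this interval is thus bounded by $L$. The energy inequality for increasing processes gives $\|\operatorname{tr}\Delta_k\|_q\le CqL$. Also $\|\eta_k\|_q\le Cq$.

The first term in (A.6) is a martingale difference. The second terms are independent and centred, conditionally on $Z$. Burkholder's inequality for martingale differences,
$$
\Bigl\|\sum_kY_k\Bigr\|_q\le Cq\Bigl(\sum_k\|Y_k\|_q^2\Bigr)^{1/2},
$$
gives the required bounds for both.

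For the third term we use the forward–backward decomposition of Lyons and Zheng [21]. Fix an entry of $V$, and let $J$ be the flow from Proposition 2.1. Put $\psi(x,y)=J(x,y)/\omega_{xy}$ on open edges, and
$$
F(x)=\sum_y\frac{\omega_{xy}}{\pi(x)}\psi(x,y),\qquad x\in\mathcal C .
$$
Both functions are bounded by $L$, and $F=V/\pi$ on $\mathcal C\cap[-n,n]^d$. Since $\psi$ is antisymmetric,
$$
\begin{aligned}
2\sum_{k=j}^{m-1}F(Z_k)={}&F(Z_j)-F(Z_m)+\sum_{k=j}^{m-1}\bigl(F(Z_k)-\psi(Z_k,Z_{k+1})\bigr)\\
&+\sum_{k=j}^{m-1}\bigl(F(Z_{k+1})-\psi(Z_{k+1},Z_k)\bigr).
\end{aligned}
$$
For every starting point, the first sum on the right is a martingale with increments bounded by $2L$. By Azuma's inequality, it exceeds $4L\sqrt{m-j}\,\ln n$ in absolute value with probability at most $2\exp(-\ln^2n)$.

The second sum is a sum of the same kind for the reversed path. By reversibility, for any set of paths $A$,
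$$
P^\omega_0\bigl((Z_m,\dots,Z_0)\in A\bigr)\le\sum_{y\in\mathcal C\cap[-n,n]^d}\frac{\pi(y)}{\pi(0)}\,P^\omega_y\bigl((Z_0,\dots,Z_m)\in A\bigr),
$$
where the subscript indicates the starting point. So the same estimate holds with an additional factor $Cn^d$ in the probability. This settles the third term.

It is therefore very likely that, for all $0\le j<m\le n$ and $k<n$,
$$
\|\Xi_{\tau_m}-\Xi_{\tau_j}\|\le L\sqrt{m-j},\qquad
\operatorname{tr}\Delta_k+\tau_{k+1}-\tau_k\le L,
$$
and
$$
\tau_m-\tau_j\ge\frac{m-j}{2d}-L\sqrt{m-j}.
$$
The last inequality implies $m-j\le4d(\tau_m-\tau_j)+L$. In particular, $\tau_n>T$, and the walk makes at most $L$ steps in any unit interval before $T$.

Within a single step, $\Xi$ varies by at most $L$. Hence $\|\Xi_t-\Xi_s\|\le L(1+\sqrt{t-s})$ for $s\le t\le T$. Finally, for $\tau_k\le t<\tau_{k+1}$ with $t\le T$, (4.3) gives
$$
|X_t-\sigma M_t|\le|\chi(Z_k)-\chi(0)|+\sigma|M_t-M_{\tau_k}|\le L .
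$$
This completes the proof. ∎
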